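\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remarks}[definition]{Remarks}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{consequence}[definition]{Consequence}
\newtheorem{conjecture}[definition]{Conjecture}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\g{{\mathfrak g}}
\newcommand\PP{{\mathcal P}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\tr{\operatorname{tr}}
\newcommand\ol{\overline}
\newcommand\ddb{i\partial\bar\partial}
\newcommand\abs[1]{{\left\vert{#1}\right\vert}}
\newcommand\nnorm[1]{{{\vert\mkern-2mu\vert\mkern-2mu\vert}{#1}{\vert\mkern-2mu\vert\mkern-2mu\vert}}}
\newcommand\eq[1]{(\ref{eq:#1})}

\title[Sharp Wehrl-type bounds on flag manifolds]{Sharp norm bounds and
Wehrl-type inequalities for all convex functions on flag manifolds}
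\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Coherent states are shown to maximize the integral of every convex function
of the phase-space density for a large class of representations of compact
Lie groups. The class contains all multiples of fundamental weights of all
simple groups, all two-row representations of SU($n$), and thus every
irreducible representation of SU(3). The density may be normalized in any
$L^p$, and coherent states are the only maximizers unless the function is
affine. For arbitrary irreducible representations the same is proved for a
smaller class of convex functions. This gives the sharp bound between the
$p$-norm and the $q$-norm for all $0<p<q$, which Bodmann had conjectured
for SU(2).
\end{abstract}

\maketitle

\section{Introduction}

Wehrl \cite{Weh79} conjectured that coherent states have the least entropy
among all phase-space densities of quantum states. Lieb \cite{Lie78} proved
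this for the Heisenberg group and asked for the analogue for a quantum spin.
Bodmann \cite{Bod04} approached the question through suitably normalized
$p$-norms of the spin-$j$ coherent-state transform. He proved
$\nnorm{f}_q\le\nnorm{f}_p$ when $p>1/j$ and $j(q-p)$ is a positive integer,
deduced an asymptotically sharp entropy bound, and conjectured the norm bound
for all $q\ge p\ge1$.

For SU(2) these questions are settled. Lieb and Solovej \cite{LS14} proved
Lieb's conjecture, with an arbitrary convex function in place of $x\ln x$.
Bodmann's conjecture was proved by Frank \cite{Fra23} and by Kulikov, Nicola,
Ortega-Cerd\`a and Tilli \cite{KNOT}, following the isoperimetric method of
\cite{NT22,Kul22}. Lieb and Solovej \cite{LS16} also treated all convex
functions for the symmetric representations of SU($n$), and conjectured that
the phenomenon extends to other groups and representations. Cases of equality
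for the symmetric representations were determined in \cite{NRT,GO26}, under
additional conditions on the convex function or the degree.

For general compact groups, Sugita \cite{Sug02} obtained the integer moments.
The strongest result we know is the recent theorem of Zhang \cite{Zha26}. It
covers $x\ln x$ and all real powers, for $L^2$-normalized states in every
irreducible representation. It does not cover general convex functions, nor
norm bounds in which both exponents lie on the same side of $2$.

Here we prove the inequality for \textit{all} convex functions, in every
$L^p$-normalization and with all cases of equality, for two families of
highest weights. The first consists of the weights whose coherent-state
manifold is K\"ahler--Einstein. It includes fermionic Slater determinants,
spinor and adjoint representations. The second consists of the weights of
SU($n$) supported on two adjacent nodes of the Dynkin diagram. For arbitrary
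weights we prove the norm bound for all $0<p<q$, but we reach only a subclass
of the convex functions.

We start from Zhang's idea, related to work of Frank and Lieb \cite{FL12}, of
summing second variations over the generators of the group. For a general
convex function this sum has no evident sign. We show that it has the right
sign if \textit{the logarithmic derivative of a state, averaged over any level
set of its density, is no longer than the highest weight}. We derive this
bound from theorems of Berndtsson and H\"ormander, without any isoperimetric
inequality.

Section~\ref{sec:def} fixes the notation and Section~\ref{sec:con} states the
conjectures. The results and their proofs are in Section~\ref{sec:res}.
Section~\ref{sec:conc} describes what remains open.

\section{Basic definitions}\label{sec:def}

Let $G$ be a compact, simply connected Lie group with Lie algebra $\g$.
Integrals without a specified measure are taken over $G$ with respect to the
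Haar probability measure. Let $V$ carry an irreducible unitary representation
with highest weight $\lambda\ne0$ and unit highest-weight vector $\xi$. Inner
products are conjugate linear in the first entry.

We fix an invariant inner product $(\cdot,\cdot)$ on $i\g$, extend it
bilinearly to $\g_\C$, and use it to regard weights as elements of $i\g$. Let
$Y\mapsto Y^*$ be the conjugation fixing $i\g$, let $\abs Y^2=(Y,Y^*)$, and let
$(H_j)$ be an orthonormal basis of $i\g$. The root vectors are chosen with
$\abs{E_\alpha}=1$ and $E_\alpha^*=E_{-\alpha}$, so that
$[E_\alpha,E_{-\alpha}]=\alpha$. We write $\varpi_k$ for the fundamental
weights and $\rho$ for half the sum of the positive roots. On $V$,
\[
 \sum_jH_j^2=\abs\lambda^2+c,\qquad c:=2(\rho,\lambda)>0 .
\]

\begin{definition}
A vector is \textit{coherent} if it is a non-zero multiple of $g\xi$ for some
$g\in G$. For $\psi\in V$ and $p>0$ we put
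\[
 f_\psi(g):=\langle g\xi,\psi\rangle,\qquad v_\psi:=\ln\abs{f_\psi}^2,\qquad
 \nnorm{f_\psi}_p:=\Bigl(\int\abs{f_\psi}^p\Big/\int\abs{f_\xi}^p\Bigr)^{1/p}.
\]
Where $f_\psi\neq0$, the \textit{logarithmic derivative} $Z(g)\in\g_\C$ of
$\psi$ is defined by
\[
 Z_Y:=(Z,Y)=f_{Y\psi}/f_\psi,\qquad Y\in\g_\C .
\]
The index $\psi$ is often omitted.
\end{definition}

\begin{definition}
Let $\rho_\lambda$ be half the sum of the roots $\alpha$ with
$(\lambda,\alpha)>0$, and let
\[
 \kappa:=\min_{(\lambda,\alpha)>0}\frac{2(\rho_\lambda,\alpha)}{(\lambda,\alpha)}>0 .
\]
We call $\lambda$ an \textit{Einstein weight} if $2\rho_\lambda=\kappa\lambda$.
\end{definition}

\begin{remarks}
By Schur's lemma, $\nnorm{f_\psi}_2=\|\psi\|$. For spin $j$ one has
$\int\abs{f_\xi}^p=1/(pj+1)$ and $\kappa=1/j$, and the norms are those of
\cite{Bod04}.

The weight $\rho_\lambda$ is orthogonal to each simple root that is orthogonal
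to $\lambda$. Hence every positive multiple of a fundamental weight is an
Einstein weight. So are the positive multiples of $\rho$, and the highest root
of a simple group. For the weight $l\varpi_k$ of SU($n$), $\kappa=n/l$.

The function $\abs f$ lives on the flag manifold
$X=G\cdot[\xi]\subset\mathbb P(V)$. We give $X$ the conjugate complex
structure, so that the quotients $f_\phi/f_\psi$ are meromorphic. Then
$\ddb v=-\omega$ away from the zeros of $f$, where $\omega$ is the
Fubini--Study form. Let $\theta$ be the Ricci form of the invariant measure,
that is, $-\ddb$ of the logarithm of its density. The eigenvalues of $\theta$
relative to $\omega$ are the quotients in the definition of $\kappa$
\cite[Chapter 8]{Bes87}. Thus $\theta\ge\kappa\omega$, with equality exactly
for Einstein weights.
\end{remarks}

\section{Conjectured norm and entropy bounds}\label{sec:con}

The first conjecture is that of \cite{Bod04}, transferred to $G$ and extended
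to all positive exponents.

\begin{conjecture}\label{con:1}
For $0<p<q$ and $\psi\neq0$,
\begin{equation}\label{eq:nest}
 \nnorm{f_\psi}_q\le\nnorm{f_\psi}_p ,
\end{equation}
with equality if and only if $\psi$ is coherent.
\end{conjecture}

The range $p\le2\le q$ follows from \cite{Zha26}. The second conjecture is
stronger. For $p=2$, its inequality is the generalized Wehrl conjecture
of Lieb and Solovej.

\begin{conjecture}\label{con:2}
Let $p>0$ and $\nnorm{f_\psi}_p=1$. Then $\abs{f_\psi}\le1$, and every
continuous convex function $\Phi:[0,1]\to\R$ satisfies
\begin{equation}\label{eq:main}
 \int\Phi(\abs{f_\psi}^p)\le\int\Phi(\abs{f_\xi}^p).
\end{equation}
If $\Phi$ is not affine, equality holds if and only if $\psi$ is coherent.
\end{conjecture}

Even for $p=2$, we know of earlier proofs of \eq{main} for all $\Phi$ only when
$X$ is a projective space or a product of such spaces.

\section{Results}\label{sec:res}

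\begin{theorem}\label{thm:1}
Conjecture~\ref{con:2} holds if, on each simple factor of $G$, the component of
$\lambda$ is zero or of one of the following kinds:
\begin{enumerate}
\item[(a)] an Einstein weight of that factor;
\item[(b)] a weight $a\varpi_k+b\varpi_{k+1}$ of SU($n$), where $1\le k\le n-2$.
\end{enumerate}
In particular, it holds for every irreducible representation of SU(3).
\end{theorem}

\begin{consequence}
Let $\lambda$ be as in Theorem~\ref{thm:1}.

(i) Every density matrix $D$ on $V$ and every continuous convex $\Phi$ satisfy
$\int\Phi(\langle g\xi,Dg\xi\rangle)\,dg\le\int\Phi(\abs{f_\xi}^2)$. This
follows from the spectral decomposition of $D$ and convexity.

(ii) Let $\Omega\subset G$ have measure $0<\abs\Omega<1$, and let
$\Omega^*=\{\abs{f_\xi}^p>t\}$ have the same measure. If
$\nnorm{f_\psi}_p=1$, then
\[
 \int_\Omega\abs{f_\psi}^p\le\int(\abs{f_\psi}^p-t)_++t\abs\Omega
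 \le\int_{\Omega^*}\abs{f_\xi}^p ,
\]
and the second inequality is strict unless $\psi$ is coherent.
\end{consequence}

The second theorem makes no assumption on the representation.

\begin{theorem}\label{thm:2}
For every $G$ and $\lambda$, the assertions of Conjecture~\ref{con:2} hold for
all continuous convex $\Phi\in C^2(0,1)$ such that
$x^{2+2\kappa/p}\,\Phi''(x)$ is non-decreasing.
\end{theorem}

\begin{consequence}
Conjecture~\ref{con:1} holds for every $G$ and $\lambda$, by the choice
$\Phi(x)=x^{q/p}$. The choices $x\ln x$, $x^s$ with $s>1$, and $-x^s$ with
$0<s<1$, for $p=2$, give the theorem of \cite{Zha26}.
\end{consequence}

\subsection{Proof of Theorems~\protect\ref{thm:1} and~\protect\ref{thm:2}}

Level sets are smoothed as follows. A \textit{bump} is a log-concave
probability density $W\in C_c^\infty(\R)$. Given a bump and $\gamma>0$, put
\[
 T(s):=\int_s^\infty W,\qquad
 \Psi_\gamma:=W*\bigl(\gamma^{-1}e^{-\gamma s_+}\bigr),\qquad
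 R_\gamma:=-\Psi_\gamma'=W*\bigl(e^{-\gamma s}1_{s>0}\bigr).
\]
Then
\begin{equation}\label{eq:ode}
 \gamma\Psi_\gamma=R_\gamma+T,\qquad R_\gamma'+\gamma R_\gamma=W .
\end{equation}
The function $\Psi_\gamma$ is smooth, positive and constant near $-\infty$.
Convolutions of log-concave functions are log-concave. So
$\chi=-\ln\Psi_\gamma$ is convex, and $0\le\chi'\le\gamma$ by \eq{ode}.

We call a smooth function $\Lambda\ge0$ that vanishes near $-\infty$
\textit{tame} if
\begin{equation}\label{eq:tame}
 \Bigl|\int\Lambda(v)\,Z\Bigr|\le\abs\lambda\int\Lambda(v)
 \qquad\text{for all }\psi\ne0 .
\end{equation}
Lemma~\ref{lem:psh} shows that $R_\kappa$ is always tame. Under the hypothesis
of Theorem~\ref{thm:1}, every bump is tame. For simple groups this is the
content of Lemmas~\ref{lem:einstein} and~\ref{lem:adjacent}. For a product, fix
all group variables but one. Then $f_\psi$ becomes the transform of a vector in
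the remaining factor, and the corresponding component of $Z$ is its logarithmic
derivative. Integrating over the other variables gives \eq{tame} for each
component of $Z$ and $\lambda$, and hence for $Z$ and $\lambda$.

\begin{proof}[Proof of both theorems]
Put $\sigma=p/2$ and $a(\psi)=\ln\nnorm{f_\psi}_p^2$. Let $\partial_j$ denote
the derivative along the flow $r\mapsto e^{rH_j/2}\psi$, and let
$\mu=\sum_j(\partial_ja)H_j$. By Lemma~\ref{lem:norm}, $\mu$ is continuous in
$\psi$ and $\abs\mu\le\abs\lambda$, with equality only at coherent vectors.
Moreover,
\begin{equation}\label{eq:lapa}
 \sum_j\partial_j^2a=c+\sigma(\abs\lambda^2-\abs\mu^2).
\end{equation}

\textit{Step 1: A differential inequality.}
Let $F$ be smooth and zero near $-\infty$, and suppose that
$\Lambda=F''-\sigma F'$ is tame. Define
\[
 I(\psi)=\int F(v_\psi-a(\psi)),\qquad
 L=\sum_j\bigl(\partial_j^2+2\sigma(\mu,H_j)\partial_j\bigr).
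\]
The chain rule, together with \eq{lapa} and \eq{wave} below, gives
$\partial_jI=\int F'\,(Z-\mu,H_j)$ and
\[
 \sum_j\partial_j^2I=(\abs\lambda^2+\abs\mu^2)\int F''
 -2\Bigl(\mu,\int F''Z\Bigr)-\sigma(\abs\lambda^2-\abs\mu^2)\int F' ,
\]
where $F'$ and $F''$ are evaluated at $v-a$. Note that $v-a$ belongs to a
multiple of $\psi$, which has the same $Z$. Hence \eq{tame} applies, and
\begin{equation}\label{eq:sub}
\begin{split}
 LI&=(\abs\lambda^2+\abs\mu^2)\int\Lambda(v-a)
      -2\Bigl(\mu,\int\Lambda(v-a)Z\Bigr)\\
   &\ge(\abs\lambda-\abs\mu)^2\int\Lambda(v-a).
\end{split}
\end{equation}

\textit{Step 2: Elementary convex functions.}
Fix $0<t<1$ and put $s_0=\sigma^{-1}\ln t$. For Theorem~\ref{thm:1}, let
$\Phi_t(x)=(x-t)_+$. For Theorem~\ref{thm:2}, let $\Phi_t$ be the $C^1$
function that vanishes on $[0,t]$ and has $\Phi_t''(x)=x^{-2-\kappa/\sigma}$
for $x>t$. With $F(s)=\Phi_t(e^{\sigma s})$, the distribution $F''-\sigma F'$
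is a positive multiple of $\delta_{s_0}$ in the first case, and of
$e^{-\kappa(s-s_0)}1_{s>s_0}$ in the second.

The corresponding $I$ is continuous and invariant under scaling, so it has a
maximizer $\psi$. We claim that $\psi$ is coherent. Suppose it is not.

Let $W$ be a bump supported in $[s_0-\epsilon,s_0+\epsilon]$, and let
$F_\epsilon=F*W(\cdot+s_0)$. Up to a positive factor independent of
$\epsilon$, the function $\Lambda_\epsilon=F_\epsilon''-\sigma F_\epsilon'$
equals $W$ in the first case and $R_\kappa$ in the second. Thus it is tame.
Since $v-a$ is bounded above uniformly in the vector, the associated
$I_\epsilon$ converge uniformly to $I$.

For $\delta>0$, let $\phi_\epsilon$ maximize
$I_\epsilon(\phi)-\delta\|\phi-\psi\|^2$ on the ball
$\|\phi-\psi\|\le\|\psi\|/2$. Then $\phi_\epsilon\to\psi$ as $\epsilon\to0$.
At an interior maximum, the first derivatives along the flows vanish and the
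second derivatives are non-positive. So for small $\epsilon$,
\begin{equation}\label{eq:pen}
 LI_\epsilon(\phi_\epsilon)\le C\delta ,
\end{equation}
with $C$ independent of $\delta$ and $\epsilon$.

On the other hand, $I(\psi)\ge I(\xi)>0$, so $v_\psi-a(\psi)>s_0$ on a
non-empty open set. Also $v_\psi-a(\psi)<s_0$ on a non-empty open set, because
$f_\psi$ has a zero by Lemma~\ref{lem:id}. Therefore $\int R_\kappa(v-a)$ and
$\int T(v-a)$, evaluated at $\phi_\epsilon$, have positive lower limits, with
bounds independent of $\delta$. By \eq{iso}, so does $\int W(v-a)$. Since
$\abs{\mu(\psi)}<\abs\lambda$, inequality \eq{sub} contradicts \eq{pen} for
small $\delta$.

All coherent vectors give the same value of $I$. Thus \eq{main} holds for
$\Phi_t$, strictly if $\psi$ is not coherent. Letting $t\to1$ shows that
$\nnorm{f_\psi}_p=1$ implies $\abs{f_\psi}\le1$.

\textit{Step 3: General convex functions.}
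Let $\nnorm{f_\psi}_p=1$, and let $d(\Phi)$ be the right side of \eq{main}
minus the left side. It vanishes on affine functions. A continuous convex
$\Phi$ differs by an affine function from
\[
 \int_{(0,1)}\bigl[(x-t)_+-x(1-t)\bigr]\,\Phi''(dt).
\]
The bracket is at most $t(1-t)$ in modulus, and $t(1-t)$ is integrable with
respect to the measure $\Phi''$. Hence
\[
 d(\Phi)=\int_{(0,1)}d\bigl((\cdot-t)_+\bigr)\,\Phi''(dt),
\]
with absolute convergence. Together with Step~2 this proves
Theorem~\ref{thm:1}.

In Theorem~\ref{thm:2}, the non-decreasing function
$n(x)=x^{2+\kappa/\sigma}\Phi''(x)$ tends to $0$ as $x\to0$, because $\Phi$ is
bounded. So $\Phi''=\int\Phi_t''\,dn(t)$, and Fubini's theorem gives
$d(\Phi)=\int d(\Phi_t)\,dn(t)$. The measure $dn$ is non-zero unless $\Phi$ is
affine, and Step~2 completes the proof.
\end{proof}

\subsection{Ingredients of the proof for general groups}

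We begin with integration by parts. Identity \eq{car} is a version of Carlen's
identity \cite{Car91,Bod04}. It and \eq{wave} appear in equivalent forms in
\cite{Zha26}.

\begin{lemma}\label{lem:id}
Let $\psi\ne0$. Let $F$ and $R$ be smooth real functions, with $F$ constant and
$R$ zero near $-\infty$. Then
\begin{gather}
 \int F'(v)\,Z=\int\Ad_g\bigl(F'(v)\lambda+2F(v)\rho\bigr)\,dg\ \in\ i\g,
 \label{eq:mean}\\
 \int R'(v)\abs Z^2=\abs\lambda^2\int R'(v)+c\int R(v),\label{eq:car}\\
 \int R'(v)\bigl(\abs{Z_{E_{-\alpha}}}^2-\abs{Z_{E_\alpha}}^2\bigr)
 =\int R(v)\,(Z,\alpha).\label{eq:comm}
\end{gather}
The function $f_\psi$ has a zero. Finally, $U(\psi)=\int F(v_\psi)$ satisfies
\begin{equation}\label{eq:wave}
 \partial_jU=\int F'(v)\,(Z,H_j),\qquad
 \sum_j\partial_j^2U=\int\bigl(\abs\lambda^2F''(v)+cF'(v)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde Y$ be the left-invariant complex vector field given by
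$Y\in\g_\C$. Then $\tilde Yf=-fZ_{\Ad_gY}$ and
$\tilde Y\bar f=\langle\psi,gY\xi\rangle$. Since $E_\alpha\xi=0$ for
$\alpha>0$, it follows that
\[
 Z=\Ad_g\Bigl(\lambda-\sum_{\alpha>0}(\tilde E_\alpha v)E_{-\alpha}\Bigr).
\]
In particular $(Z,Z)=\abs\lambda^2$. Integration by parts gives \eq{mean},
because $\tilde E_\alpha\Ad_gE_{-\alpha}=\Ad_g\alpha$.

Let $D_Y$ be the right-invariant field with $D_Yf_\phi=if_{Y\phi}$ for all
$\phi$. Then $D_Yv=i(Z_Y-\ol{Z_{Y^*}})$, and $\int D_Y(R(v)Z_{Y'})=0$ reads
\[
 \int R(v)\Bigl(\frac{f_{YY'\psi}}{f_\psi}-Z_YZ_{Y'}\Bigr)
 =\int R'(v)\bigl(\ol{Z_{Y^*}}-Z_Y\bigr)Z_{Y'} .
\]
Summing over $Y=Y'=H_j$ gives \eq{car}. Subtracting the cases
$(Y,Y')=(E_{\pm\alpha},E_{\mp\alpha})$ from each other gives \eq{comm}. If $f$
had no zero, \eq{car} would also hold for $R=1$ and give $c=0$.

The function $\zeta\mapsto U(e^{\zeta H_j}\psi)$ depends only on
$\operatorname{Re}\zeta$. Hence $\partial_jU$ and $\partial_j^2U$ are its
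derivatives $\partial_\zeta$ and $\partial_\zeta\partial_{\bar\zeta}$ at $0$.
These equal $\int F'(v)Z_{H_j}$ and $\int F''(v)|Z_{H_j}|^2$, and \eq{wave}
follows from \eq{car}.
\end{proof}

For $H\in i\g$, let $h(H)$ be the largest eigenvalue of $H$ on $V$. Then
$h(H)\le\abs\lambda\abs H$, and $h(H)=(\lambda,H)$ if $H$ is dominant. The
vectors
\[
 \psi_\zeta:=e^{\zeta(H-h(H))/2}\psi
\]
stay bounded for $\operatorname{Re}\zeta\ge0$.

\begin{lemma}\label{lem:norm}
The function $a$ is smooth along the flows $e^{rH}$ and satisfies \eq{lapa}.
The vector $\mu$ is continuous on $V\setminus\{0\}$. It satisfies
$\abs\mu\le\abs\lambda$, with equality only if $\psi$ is coherent.
\end{lemma}

\begin{proof}
The Iwasawa decomposition gives $e^{rH/2}g\xi=\|e^{rH/2}g\xi\|\,k_r(g)\xi$,
where $k_r$ is a smooth family of diffeomorphisms of $G$. A change of variables
yields
\[
 \int F(v_{e^{rH/2}\psi})=\int F(v_\psi+b_r)\,j_r ,
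\]
with functions $b_r(g)$ and $j_r(g)$ that are smooth in $(r,g)$ and independent
of $F$ and $\psi$. So $N=\int e^{\sigma v}$ is smooth along the flow.
Approximating $e^{\sigma s}$ in $C^2$ by functions that vanish near $-\infty$,
we obtain from \eq{mean} and \eq{wave}
\[
 \mu=\frac1N\int e^{\sigma v}\Ad_g(\lambda+2\rho/\sigma)\,dg,\qquad
 \sum_j\partial_j^2N=(\sigma^2\abs\lambda^2+\sigma c)N .
\]
This proves the continuity of $\mu$ and \eq{lapa}.

For each $g$, the function $\abs{f_{\psi_\zeta}(g)}^p$ is subharmonic in
$\zeta$. Its integral $N(\psi_\zeta)$ depends only on
$r=\operatorname{Re}\zeta$, and is therefore convex in $r$. It is bounded for
$r\ge0$, so its derivative at $0$ is non-positive. This says that
$(\mu,H)\le h(H)$, and $H=\mu$ gives $\abs\mu\le\abs\lambda$.

If $(\mu,H)=h(H)$, then $N(\psi_\zeta)$ is constant for $r\ge0$. The sub-mean
value inequalities are then equalities for every $g$, so
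$\abs{f_{\psi_\zeta}(g)}^p$ is harmonic for $r>0$. This forces
$f_{\psi_\zeta}(g)$ to be constant in $\zeta$, that is, $H\psi=h(H)\psi$.

Now let $\abs\mu=\abs\lambda$. After applying an element of $G$, we may assume
that $\mu$ is dominant. Then $\abs\lambda^2\le h(\mu)=(\lambda,\mu)$ forces
$\mu=\lambda$. So $\psi$ lies in the top eigenspace of $\lambda$, which is
$\C\xi$.
\end{proof}

We use two results from complex analysis. In both, $M$ is a connected
projective manifold, and $dx$ is a smooth volume form with Ricci form
$\theta>0$. Real $(1,1)$-forms are identified with Hermitian forms.

\smallskip
\noindent\textbf{(B)} (Berndtsson \cite[Theorem 1.2]{Ber09}, applied to the
anticanonical bundle.) \textit{If $\varphi$ is smooth on $\C^d\times M$ and
$\ddb\varphi+\theta\ge0$ there, then $w\mapsto-\ln\int_Me^{-\varphi(w,x)}dx$ is
plurisubharmonic.}

\smallskip
\noindent\textbf{(H)} (H\"ormander \cite{Hor65}; see \cite{Dem82} for line
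bundles.) \textit{Let $E\to M$ be a Hermitian holomorphic line bundle with
curvature form $\theta_E$ and no non-zero holomorphic section. If $\varphi$ is
smooth and $\Theta=\theta+\theta_E+\ddb\varphi>0$, then every smooth section
$s$ of $E$ satisfies}
\[
 \int_M\abs s^2e^{-\varphi}dx\le\int_M\abs{\bar\partial s}_\Theta^2e^{-\varphi}dx,
 \qquad\abs{\bar\partial s}_\Theta:=\sup_{\Theta(\beta)=1}\abs{\bar\partial s(\bar\beta)} .
\]

\begin{lemma}\label{lem:psh}
Let $W$ be a bump. For $0<\gamma\le\kappa$, the smooth function
\[
 J_\gamma(\psi):=-\ln\int\Psi_\gamma(v_\psi)
\]
is plurisubharmonic on $V$. Write $R=R_\kappa$, and for $\psi\neq0$ put
$m=\int W(v)$, $\tilde m=\int R(v)$ and $b=\int T(v)$. Then, for all
$k=f_\phi/f_\psi$ with $\phi\in V$ and all $H\in i\g$,
\begin{gather}
 \int R'(v)\abs k^2+\frac\kappa{\tilde m+b}\Bigl|\int R(v)k\Bigr|^2\ge0,
 \label{eq:levi}\\
 m\ge\frac{\kappa\,\tilde m\,b}{\tilde m+b},\label{eq:iso}\\
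 \int R(v)\,(Z,H)\le h(H)\,\tilde m .\label{eq:smooth}
\end{gather}
In particular, $R_\kappa$ is tame.
\end{lemma}

\begin{proof}
Let $\chi=-\ln\Psi_\gamma$. The function $\varphi(\psi,x)=\chi(v_\psi(x))$ is
smooth on $V\times X$ and constant near the zeros of $f$. Elsewhere
\[
 \ddb\varphi=\chi''\,i\partial v\wedge\bar\partial v-\chi'\omega
 \ge-\kappa\omega\ge-\theta .
\]
So $J_\gamma$ is plurisubharmonic by (B).

By \eq{ode}, $\kappa\int\Psi_\kappa(v)=\tilde m+b$. Thus \eq{levi} states that
the Levi form of $J_\kappa$ at $\psi$ is non-negative in the direction $\phi$.
The choice $k=1$ gives \eq{iso}, since $\int R'(v)=m-\kappa\tilde m$.

The function $J_\kappa(\psi_\zeta)$ is subharmonic, depends only on
$r=\operatorname{Re}\zeta$, and is bounded for $r\ge0$. Hence its derivative at
$r=0$ is non-positive, which is \eq{smooth}. Finally, $\int R(v)Z$ lies in
$i\g$ by \eq{mean}. Taking it as $H$ shows that $R$ is tame.
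\end{proof}

The next lemma removes the exponential smoothing in $R_\kappa$. Its proof
bounds a total variance from below by commutators, as in the uncertainty
relation of \cite{DF77}.

\begin{lemma}\label{lem:einstein}
If $\lambda$ is an Einstein weight, then every bump is tame.
\end{lemma}

\begin{proof}
We keep the notation of Lemma~\ref{lem:psh}. We may assume $m>0$, and then
$\tilde m>0$. By \eq{mean}, the averages
\[
 \nu=\frac1m\int W(v)Z,\qquad\tilde\nu=\frac1{\tilde m}\int R(v)Z
\]
lie in $i\g$. After applying an element of $G$ to $\psi$, we may assume that
$\tilde\nu$ is dominant. Consider the Hermitian form on $\g_\C$ given by
\[
 S(Y)=\int R'(v)\abs{(Z-\nu,Y)}^2+\kappa\tilde m\abs{(\tilde\nu-\nu,Y)}^2 .
\]
It is non-negative by \eq{levi} with $\phi=Y\psi-(\nu,Y)\psi$, because $b\ge0$.

We compute its trace. From $R'=W-\kappa R$ we get
\[
 \int R'(v)=m-\kappa\tilde m,\qquad\int R'(v)Z=m\nu-\kappa\tilde m\tilde\nu .
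\]
Together with \eq{car}, this gives
\[
 \tr S=m(\abs\lambda^2-\abs\nu^2)-\kappa\tilde m(\abs\lambda^2-\abs{\tilde\nu}^2)+c\,\tilde m .
\]
Since $\nu$, $\tilde\nu$ and $\int R'(v)Z$ lie in $i\g$, all terms involving
them are the same in $S(E_\alpha)$ and in $S(E_{-\alpha})$. So \eq{comm} gives
$S(E_{-\alpha})-S(E_\alpha)=\tilde m(\tilde\nu,\alpha)$. The $E_{-\alpha}$ are
orthonormal and $S\ge0$, whence
\[
 \tr S\ge\sum_{\alpha>0}S(E_{-\alpha})\ge2\tilde m(\rho,\tilde\nu).
\]
We have shown, so far for arbitrary $\lambda$, that
\begin{equation}\label{eq:key}
 m(\abs\lambda^2-\abs\nu^2)\ge
 \tilde m\bigl[\kappa(\abs\lambda^2-\abs{\tilde\nu}^2)-2(\rho,\lambda-\tilde\nu)\bigr].
\end{equation}

Now $2(\rho-\rho_\lambda)$ is a sum of positive roots orthogonal to $\lambda$,
and $2\rho_\lambda=\kappa\lambda$. Hence $2(\rho,\lambda)=\kappa\abs\lambda^2$
and $2(\rho,\tilde\nu)\ge\kappa(\lambda,\tilde\nu)$. The bracket in \eq{key} is
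therefore at least $\kappa(\lambda-\tilde\nu,\tilde\nu)$. This is non-negative
by \eq{smooth} with $H=\tilde\nu$. Thus $\abs\nu\le\abs\lambda$.
\end{proof}

\subsection{Ingredients of the proof for unitary groups}

For the weights in (b) we bound the extreme eigenvalues of the matrix $\nu$.
The model for this is the proof by Fefferman, Jodeit and Perlman \cite{FJP72}
of a monotonicity property of spherical surface measure, in which a first
derivative on the sphere is expressed as a second derivative under
translations.

We work with U($n$) and write weights as partitions
$\lambda_1\ge\dots\ge\lambda_n=0$, now allowing $\lambda=0$. Call $\lambda$
\textit{short} if at most one entry differs from both $\lambda_1$ and $0$. The
weights in (b) are short. Shortness is preserved by deleting the first entry
and by passing to the dual weight $\lambda^*_j=\lambda_1-\lambda_{n+1-j}$.

Let $\PP_\lambda$ be the space of polynomials $P$ on the $n\times n$ matrices
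such that $P(YB)=P(Y)\prod_jB_{jj}^{\lambda_j}$ for all upper triangular $B$.
By the Borel--Weil theorem, these are exactly the functions
$P(Y)=\langle\psi,Y\xi\rangle$ with $\psi\in V$. So $v=\ln\abs P^2$ on U($n$),
and we regard $J_\gamma$ as a function $J_\gamma^\lambda$ on $\PP_\lambda$.

Suppose that $\lambda_1=\dots=\lambda_k$, and let
$\lambda'=(\lambda_{k+1},\dots,\lambda_n)$. For an $n\times k$ matrix $Y$ of
rank $k$, choose an isometry $\iota_Y$ of $\C^{n-k}$ onto the orthogonal
complement of its range. Define
\[
 u(P,Y):=J_\gamma^{\lambda'}\bigl(P(Y,\iota_Y\,\cdot\,)\bigr).
\]
This smooth function does not depend on the choice of $\iota_Y$. It depends on
$Y$ only through the range of $Y$ and $\tau=\ln\det Y^*Y$. Indeed, $e^{-u}$ is
the average of $\Psi_\gamma(v(g)+\lambda_1\tau)$ over those $g\in\mathrm U(n)$
whose first $k$ columns span this range. In particular,
$0\le u_\tau\le\gamma\lambda_1$, where the subscript denotes a derivative.

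Let $\omega_0$ be the form on the Grassmannian with local potential
$\ln\det Y^*Y$. The invariant measure has Ricci form $n\omega_0$. At fixed
$\tau$, put $A=\ddb u+u_\tau\omega_0$. This is a Hermitian form on the tangent
vectors $\beta$ to the product of $\PP_\lambda$ and the Grassmannian.

\begin{lemma}\label{lem:fibre}
If $J_\gamma^{\lambda'}$ is plurisubharmonic, then $A\ge0$,
$u_{\tau\tau}\ge0$, and $\abs{\partial u_\tau(\beta)}^2\le u_{\tau\tau}A(\beta)$.
\end{lemma}

\begin{proof}
For $Q\in\PP_{\lambda'}$, the function
$C\mapsto J_\gamma^{\lambda'}(Q(C\,\cdot))$ is plurisubharmonic on the matrices
of size $n-k$. It equals $J_\gamma^{\lambda'}(Q)$ at unitary $C$. By the
singular value decomposition and the maximum principle on the polydisc, it is
at most $J_\gamma^{\lambda'}(Q)$ at every contraction $C$.

Let $\iota:\C^{n-k}\to\C^n$ be any isometry. Adding multiples of the columns of
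$Y$ to the later columns does not change $P$. Hence
$P(Y,\iota\,\cdot)=P(Y,\iota_YC\,\cdot)$ with the contraction
$C=\iota_Y^*\iota$. It follows that
\[
 u(P,Y)=\max_\iota J_\gamma^{\lambda'}\bigl(P(Y,\iota\,\cdot)\bigr),
\]
so $u$ is plurisubharmonic in $(P,Y)$.

For any $z\in\C$, the vector $\beta$ has a lift to the variables $(P,Y)$ on
which $\partial\tau=z$. On this lift, the Levi form of $u$ equals
$A(\beta)+2\operatorname{Re}(\bar z\,\partial u_\tau(\beta))+u_{\tau\tau}\abs z^2$.
This is non-negative for all $z$ and $\beta$, which gives the three
inequalities.
\end{proof}

\begin{lemma}\label{lem:rate}
If $\lambda$ is short and $\gamma\lambda_1\le n$, then $J_\gamma^\lambda$ is
plurisubharmonic.
\end{lemma}

\begin{proof}
For $\lambda=0$, the function is $\chi(\ln\abs P^2)$ with $\chi$ convex and
non-decreasing. For $\lambda=l\varpi_k$, Lemma~\ref{lem:psh} applies with
$\kappa=n/l$. Otherwise $\lambda$ consists of $k\ge1$ entries $l$, one entry
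$0<b<l$, and zeros.

Since $\gamma l\le n$, we have $\gamma b\le n-k$ or $\gamma(l-b)\le k+1$.
Passing to $\lambda^*$ exchanges these two conditions. It only replaces $V$ by
its complex conjugate and preserves the distribution of $\abs f$. So we may
assume $\gamma b\le n-k$.

Then $J_\gamma^{\lambda'}$ is plurisubharmonic for
$\lambda'=(b,0,\dots,0)$, by Lemma~\ref{lem:psh}. Lemma~\ref{lem:fibre} and
$u_\tau\le n$ give $\ddb u+n\omega_0\ge0$ at $\tau=0$. Now apply (B) on the
Grassmannian, over which $e^{-u}$ integrates to $e^{-J_\gamma^\lambda}$.
\end{proof}

\begin{lemma}\label{lem:adjacent}
If $\lambda$ is a short weight of SU($n$), then every bump is tame.
\end{lemma}

\begin{proof}
For $e\in\C^n$, let $x_j(g)=\abs{\langle e,g_j\rangle}^2$, where $g_j$ is the
$j$-th column of $g\in\mathrm U(n)$. We first show that every
$P\in\PP_\lambda$ satisfies
\begin{equation}\label{eq:rows}
 \int W(v)\sum_j\lambda_jx_j\ge\int T(v)\sum_j(n+1-2j)x_j .
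\end{equation}
If $\lambda=0$, then $v$ is constant and both sides vanish. Otherwise we use
induction on $n$. Fix $g_1$, apply \eq{rows} in its orthogonal complement, and
integrate over $g_1$. This gives
\[
 \int W(v)\sum_{j\ge2}\lambda_jx_j\ge\int T(v)\sum_{j\ge2}(n+2-2j)x_j .
\]
Since $\sum_jx_j=\abs e^2$, it remains to prove for $\abs e=1$ that
\begin{equation}\label{eq:first}
 \lambda_1\int W(v)\,x_1\ge\int T(v)\,(nx_1-1).
\end{equation}

Take $k=1$ and $\gamma=(n-1)/\lambda_1$ in the definition of $u$, and keep $P$
fixed. Since $\gamma\lambda_2\le n-1$, Lemma~\ref{lem:rate} shows that
Lemma~\ref{lem:fibre} applies. We use (H) for the tautological line bundle over
$\mathbb{CP}^{n-1}$, which has curvature $-\omega_0$, with the weight $u$ at
$\tau=0$. Putting $w=n-1-u_\tau\ge0$, we have
\[
 \Theta=(n-1)\omega_0+\ddb u=w\,\omega_0+A .
\]
Assume for the moment that $w>0$. Let $s$ be the section that assigns to each
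line the orthogonal projection of $e$ onto it. Then $\abs s^2=x_1$ and
$\abs{\bar\partial s}^2_{\omega_0}=1-x_1$. We have
$\bar\partial(ws)=w\,\bar\partial s-s\,\bar\partial u_\tau$, so
Lemma~\ref{lem:fibre} and the Cauchy--Schwarz inequality give
\[
 \abs{\bar\partial(ws)}_\Theta^2\le w(1-x_1)+u_{\tau\tau}x_1 .
\]
Hence (H) yields
\[
 \int_{\mathbb{CP}^{n-1}}\bigl[(w^2-u_{\tau\tau})x_1-w(1-x_1)\bigr]e^{-u}\le0 .
\]
The assumption $w>0$ is removed by arguing with $(1-\epsilon)u$ and letting
$\epsilon\to0$.

With $B=we^{-u}=(n-1+\partial_\tau)e^{-u}$, the integrand equals
$B(nx_1-1)+B_\tau x_1$. By \eq{ode}, $B$ and $B_\tau$ are the averages of
$\lambda_1T(v)$ and $-\lambda_1^2W(v)$ over the columns $g_2,\dots,g_n$. This
proves \eq{first}, and with it \eq{rows}.

Now equip $i\,\mathfrak{su}(n)$ with the trace form. Then $2\rho$ is the
diagonal matrix with entries $n+1-2j$. The highest weight is the diagonal
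matrix with entries $\lambda_j-\bar\lambda$, where $\bar\lambda$ is the mean of
the $\lambda_j$. Assume $m=\int W(v)>0$ and let $\nu=m^{-1}\int W(v)Z$. By
\eq{mean} with $F=-T$, inequality \eq{rows} says that
$\langle e,(\nu+\bar\lambda)e\rangle\ge0$ for all $e$.

The complex conjugate of $\psi$ lies in the representation with the short
weight $\lambda^*$. Passing to it translates $v$ on the right by the longest
Weyl group element and changes $\nu$ into $-\nu$. The same bound therefore
gives $\nu+\bar\lambda\le\lambda_1$.

So the eigenvalues of $\nu+\bar\lambda$ lie in $[0,\lambda_1]$ and have the sum
$\sum_j\lambda_j$. The extreme points of the set of such $n$-tuples have at
most one entry strictly between $0$ and $\lambda_1$. They are thus the
permutations of $(\lambda_1,\dots,\lambda_n)$. By convexity of the norm,
$\abs\nu\le\abs\lambda$.
\end{proof}

\section{Conclusion}\label{sec:conc}

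Conjecture~\ref{con:1} now holds in full. Conjecture~\ref{con:2} is proved here
for the weights in Theorem~\ref{thm:1}, but not for all weights. A generic
weight of SU(4), for instance, is covered only by Theorem~\ref{thm:2}.

The missing step is the tameness of bumps, which is the only place where the
hypothesis on $\lambda$ enters. Inequality \eq{key} holds for every weight, but
its right side can be negative when $\lambda$ is not Einstein. This happens at
$\tilde\nu=0$. The reason is that (B) is used with a single rate $\kappa$,
although the ratio of $\theta$ to $\omega$ varies with the direction. The
argument for unitary groups avoids this by using a separate rate for each
column. However, it controls only the largest and the smallest eigenvalue of
$\nu$. A proof that $\abs\nu\le\abs\lambda$ for all weights would settle the
conjecture completely.

\end{document}
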